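# Nondeterministic Time Versus the Communication Hierarchy

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how easy it can be to compute a function that is hard for Arthur–Merlin communication, or for the communication polynomial hierarchy $\mathsf{PH}^{cc}$. The best previous lower bounds against these classes are for functions computed with an $\mathsf{NP}$ oracle. It was open whether every function in $\mathsf{NEXP}$ has an Arthur–Merlin protocol of cost $O(\log n)$. We prove:

- **$\mathsf{NEXP}\not\subset\mathsf{PH}^{cc}$.** Nondeterministic time $2^{(\log n)^{\omega(1)}}$ already suffices. Also, for every $k$, some function in nondeterministic quasi-polynomial time requires Arthur–Merlin communication $\Omega((\log n)^k)$ on infinitely many input lengths.

- **Recognizing hard objects is equivalent to constructing them.** Fix any $\mathsf{NP}$-checkable notion of "simple" that covers at most half of the strings of each length. An algorithm that accepts some strings but no simple ones can be turned into a nondeterministic algorithm that prints one canonical non-simple string. The conversion works infinitely often, in quasi-polynomial time, with short advice.

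The second result extends Williams's equivalence between useful properties and $\mathsf{NEXP}$ circuit lower bounds to models in which simple objects need not have small circuits. We obtain the first result by applying it to matrix rigidity.

## 1 Introduction

Babai, Frankl and Simon [BFS86] introduced two-party analogues of the standard complexity classes, with polylogarithmic communication in place of polynomial time. Two classes in this framework have resisted explicit lower bounds ever since (see [GPW18]):

(a) $\mathsf{AM}^{cc}$, where Alice and Bob toss public coins and then check a short proof, and

(b) $\mathsf{PH}^{cc}$, which contains $\mathsf{AM}^{cc}$ and allows a constant number of alternating quantifiers.

(Definitions are in Section 2.) A random function $F:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ is hard for both. How low can the *time complexity* of a hard function be?

The main advance on this question is due to Alman and Chen [AC19], who proved
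$$\mathsf{TIME}\big[2^{(\log n)^{\omega(1)}}\big]^{\mathsf{NP}}\not\subset\mathsf{PH}^{cc}.$$
Their proof constructs rigid matrices. An $h\times h$ matrix over $\mathbb F_2$ is *$(R,\delta)$-rigid* if it differs from every matrix of rank at most $R$ in more than $\delta h^2$ entries. Bhangale, Harsha, Paradise and Tal [BHPT20] improved the construction, giving a nondeterministic polynomial-time machine whose outputs are all rigid for infinitely many $h$.

Different paths of that machine may output different matrices, so it does not define a function. One can select a single matrix with many adaptive $\mathsf{NP}$ queries, which accounts for the oracle above. Without the oracle, to our knowledge, no $\omega(\log n)$ lower bound on Arthur–Merlin communication was known for any function in $\mathsf{NEXP}$.

**Lower bounds without the oracle.** We remove the oracle and keep the time bound.

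**Theorem 1.1.** *Let $t(n)\ge 2^{(\log n)^{\omega(1)}}$ be time constructible. Some function in $\mathsf{NTIME}[t(n)]$ is not in $\mathsf{PH}^{cc}$, even if parity quantifiers are allowed. In particular, $\mathsf{NEXP}\not\subset\mathsf{PH}^{cc}$ and $\mathsf{NEXP}\not\subset\mathsf{AM}^{cc}$.*

Any fixed polylogarithmic lower bound can be reached inside $\mathsf{NQP}=\mathsf{NTIME}[2^{(\log n)^{O(1)}}]$.

**Theorem 1.2.** *There is a $\delta>0$ such that for every $k$, some function $F\in\mathsf{NQP}$ has the following property for infinitely many $n$. The matrix of $F_n$ contains a $(2^{(\log n)^k},\delta)$-rigid submatrix, and the Arthur–Merlin communication complexity of $F_n$ is $\Omega((\log n)^k)$.*

Say that a nondeterministic algorithm *prints* a string $u$ if some path outputs $u$ and every other path either outputs $u$ or fails. Our proof also gives a single-valued construction of rigid matrices, without advice.

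**Corollary 1.1.** *There is a $\delta'>0$ such that for every $k$, some nondeterministic polynomial-time algorithm, on input $1^N$, prints a $(2^{(\log\log N)^k},\delta')$-rigid $N\times N$ matrix for infinitely many $N$.*

**Useful properties versus explicit constructions.** Our starting point is a theorem of Williams [Wil13]. For the standard circuit classes $\mathcal C$, proving $\mathsf{NEXP}\not\subset\mathcal C$ is equivalent to exhibiting an efficient *useful property*: an algorithm that accepts some truth table and rejects all truth tables of small $\mathcal C$-circuits. The property need not accept many strings, and it need not single one out. The accepted strings are treated as witnesses, and if all of them are hard, any one of them can be guessed and used for derandomization.

The machine of [BHPT20] is a useful property against non-rigid matrices. However, Williams's theorem rests on the easy witness lemma [IKW02], which needs the simple objects to have small circuits. Alice and Bob are computationally unbounded, so a cheap protocol supplies no such circuit. We show that an $\mathsf{NP}$ test for simplicity is enough.

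Call a set $E\subseteq\{0,1\}^*$ *thin* if it contains at most half of the strings of each sufficiently large length.

**Theorem 1.3.** *Let $E\in\mathsf{NP}$ be thin. The following are equivalent.*

1. *(Useful property.) For every $\varepsilon>0$ there is a nondeterministic quasi-polynomial-time algorithm $V$ with the following guarantee. For infinitely many $N$, there is a string $\beta$ of length at most $2^{(\log N)^\varepsilon}$ such that $\{w\in\{0,1\}^N: V(\beta,w)\text{ accepts}\}$ is nonempty and disjoint from $E$.*

2. *(Explicit construction.) For every $\varepsilon>0$ there is a nondeterministic algorithm $P$, running in time quasi-polynomial in its first argument, with the following guarantee. For infinitely many $n$, there is a string $\alpha$ of length at most $2^{(\log n)^\varepsilon}$ such that $P(n,\alpha)$ prints an $n$-bit string outside $E$.*

To see the idea, consider the strings accepted by $V$. If one of them has a small nondeterministic circuit, then that circuit is short advice from which we can print it.

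Otherwise, every accepted string is hard for nondeterministic circuits, and guessing any of them lets us derandomize Arthur–Merlin games. We then run an Arthur–Merlin protocol that constructs a string outside $E$ unconditionally. Its output is canonical, so the choice of hard string has no effect on what is printed.

The property is useful only on some unknown set of lengths, so this protocol must work at lengths that we dictate. Section 3 supplies such a protocol.

Our hard functions are not known to lie in $\mathsf{NP}$, and all our lower bounds hold only infinitely often. The question for specific functions, such as inner product, remains open.

## 2 Preliminaries

Logarithms are base two. A two-party function is a family $F=\{F_n\}$ with $F_n:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$. It is in $\mathsf{NTIME}[t(n)]$ if the pairs $(x,y)$ with $F_n(x,y)=1$ can be recognized in nondeterministic time $O(t(n))$. When a nondeterministic subroutine fails, its caller fails too. All algorithms are clocked, so their time bounds hold on every advice string.

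### 2.1 Communication and Rank

An *Arthur–Merlin protocol of cost $a$* for $F_n$ is a distribution over unions of at most $2^a$ rectangles. Each 1-input must be covered with probability at least $2/3$, and each 0-input with probability at most $1/3$. The class $\mathsf{AM}^{cc}$ allows cost $(\log n)^{O(1)}$.

A *two-party circuit* has unbounded fan-in AND, OR and NOT gates. Each leaf is an arbitrary Boolean function of $x$ alone or of $y$ alone, and leaves count toward the size. The class $\mathsf{PH}^{cc}$ consists of the functions with two-party circuits of constant depth and size $2^{(\log n)^{O(1)}}$. Allowing parity quantifiers means also allowing XOR gates.

The *$\delta$-probabilistic rank* of $F_n$ is the least $R$ for which some distribution over $\mathbb F_2$-matrices of rank at most $R$ gets each entry of $F_n$ right with probability at least $1-\delta$ (see [AW17]). By averaging, an $(R,\delta)$-rigid submatrix forces the $\delta$-probabilistic rank above $R$. The next fact is standard, and its second part is due to Razborov [Raz87, Raz89].

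**Proposition 2.1.** *Fix $\delta>0$ and $D$.*

1. *An Arthur–Merlin protocol of cost $a\ge1$ gives $\delta$-probabilistic rank $2^{O(a)}$.*
2. *A two-party circuit of depth $D$ and size $S\ge 2$, with XOR gates allowed, gives $\delta$-probabilistic rank $2^{O((\log S)^{D+1})}$.*

**Proof.** Rank is subadditive, and it is submultiplicative under entrywise products.

For (1), sample the rectangles and view them as matrices $B_i$ of rank at most one. Choose four independent random subsets $J_1,\dots,J_4$ of the indices. The entrywise expression $1-\prod_{e=1}^4(1-\sum_{i\in J_e}B_i)$ has rank $2^{O(a)}$. It computes each entry of $F_n$ with error at most $1/3+1/16<2/5$. Take the entrywise majority of a sufficiently large constant number of independent copies.

For (2), approximate each AND and OR gate in the same way, using $\lceil\log(S/\delta)\rceil$ subsets. This gives a random polynomial in the leaves, of degree at most $\lceil\log(S/\delta)\rceil^D$, with error at most $\delta$ on each input. Every monomial has rank at most one. $\square$

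### 2.2 Three Tools

The first tool is a useful property against non-rigid matrices.

**Theorem 2.1** (Bhangale–Harsha–Paradise–Tal [BHPT20])**.** *There are constants $\delta\in(0,1/4]$ and $C$, and a nondeterministic polynomial-time machine, such that for infinitely many $h$ the following holds. On input $1^h$ the machine has an accepting path, and every accepting path outputs a $(2^{\log h/(C\log\log h)},\delta)$-rigid $h\times h$ matrix.*

The second converts nondeterministic hardness into hitting sets.

**Theorem 2.2** (Shaltiel–Umans [SU05])**.** *There are a constant $g$ and a deterministic polynomial-time algorithm $H$ with the following property. Let $Y$ be the truth table of a function with no nondeterministic circuit of size $s^g$. Then $H(Y,1^s)$ is a set of $s$-bit strings, and every nondeterministic circuit of size at most $s$ that accepts at most half of its inputs rejects some member of this set.*

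A circuit with fewer than $s$ inputs reads a prefix of the string. The third tool is a low-degree test. For $\varphi:\mathbb F^r\to\mathbb F$, write
$$\Delta_d\varphi(x,h)=\sum_{e=0}^{d+1}(-1)^e\binom{d+1}{e}\varphi(x+eh).$$
This vanishes identically when $\varphi$ is a polynomial of total degree at most $d$.

**Theorem 2.3** (Rubinfeld–Sudan [RS96])**.** *Let $\mathbb F$ be a prime field with $|\mathbb F|>2d+2$, and let $\eta\le 1/(4(d+2)^2)$. If $\Pr_{x,h}[\Delta_d\varphi(x,h)\ne0]\le\eta$, then $\varphi$ agrees with some polynomial of total degree at most $d$ on all but a $2\eta$ fraction of $\mathbb F^r$.*

### 2.3 Related Work

**Rigidity.** The constructions of [AC19, BHPT20] were later made to work on almost all lengths [CLW20] and at distance close to $1/2$ [CL21]. These results also use an $\mathsf{NP}$ oracle or allow many outputs. With the oracle, Theorem 2.1 gives an $\Omega(n/\log n)$ Arthur–Merlin lower bound for a function in $\mathsf E^{\mathsf{NP}}$. Our improvement is in the class containing the hard function, and we do not match that communication bound.

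**Easy witnesses.** Splitting on whether witnesses have small circuits is the method of [IKW02, Wil13]. Murray and Williams [MW18] brought it down to $\mathsf{NQP}$, using a Merlin–Arthur lower bound that holds at one of two related lengths. Our proof follows their outline, with nondeterministic circuits and Arthur–Merlin games in place of ordinary circuits and Merlin–Arthur games.

**Arthur–Merlin constructions.** Chen, Li and Liang [CLL25] showed that every dense $\mathsf{coAM}$ property has a canonical quasi-polynomial-time Arthur–Merlin construction with short advice, for infinitely many lengths. Lemma 3.1 below is a version of their theorem with control over the lengths. We prove it in full, but its ingredients are known:

- Decoding a polynomial from a small grid is due to Miltersen and Vinodchandran [MV05]. Gutfreund, Shaltiel and Ta-Shma [GST03] observed that this decoding commits a dishonest prover.
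- The recursion on the number of variables, with a low-degree test and an extractor test at each level, is due to Shaltiel and Umans [SU09].
- The counting argument is Trevisan's analysis [Tre01] of the Nisan–Wigderson generator [NW94].
- Working upward through a self-reducible sequence of polynomials follows [IW01, TV07].

The new contributions are Theorem 1.3 and its consequences for communication and rigidity.

## 3 Arthur–Merlin Constructions at Prescribed Lengths

In this section we show that for any two suitably separated lengths, an Arthur–Merlin protocol constructs a string outside $E$ at one of them. The string $\rho$ below represents Arthur's coins, and the nondeterminism represents Merlin's reply.

**Lemma 3.1.** *Let $E\in\mathsf{NP}$ be thin. There are an integer $c$ and a nondeterministic algorithm $Q$ with the following property. Let $K$ and $M$ be sufficiently large powers of two with $M\ge K^c$, and put $T=M^{c\log K}$. Then there are strings $\alpha$ and $u\notin E$ such that:*

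1. *Either $|u|=M$ and $|\alpha|\le(K\log M)^c$, or $|u|=K$ and $\alpha$ is empty.*
2. *For every $\rho\in\{0,1\}^T$, the algorithm $Q(K,M,\alpha,\rho)$ runs in time $T$ and has a path that outputs $u$.*
3. *For at least half of these $\rho$, it prints $u$.*

We will associate $M$-bit strings with polynomials. If all the strings associated with a polynomial lie in $E$, then Merlin can prove its values from a short hash. Otherwise, one of those strings is the output we want.

In Sections 3.1 and 3.2, fix $E$, a large power of two $M$, a degree bound $d\le M$, and a power of two $m\le M$. The number of variables $r$ ranges over $1,2,4,\dots,m$. Put $\ell=4\log M$, and let $\mathbb F$ be the field whose order $q$ is the least prime above $2^\ell$. Its elements are written with $\ell+1$ bits. "Polynomial" means a polynomial over $\mathbb F$ of total degree at most $d$.

### 3.1 Few Polynomials Generate Simple Strings

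For an $r$-variate polynomial $p$, define
$$\hat p(x,y)=\langle p(x),y\rangle \bmod 2,\qquad x\in\{0,\dots,2^\ell-1\}^r,\quad y\in\{0,1\}^{\ell+1}.$$
The inner product uses the binary representation of $p(x)$. Thus $\hat p$ is a Boolean function of $b=r\ell+\ell+1$ bits.

Choose sets $I_1,\dots,I_M\subseteq[2b^2]$, each of size $b$, whose pairwise intersections have size at most $\log M$. For example, take the graphs on $b$ fixed points of $M$ distinct univariate polynomials of degree at most $\log M$, over a prime field of order between $b$ and $2b$. For a seed $\sigma\in\{0,1\}^{2b^2}$, put
$$G_p(\sigma)=\hat p(\sigma|_{I_1})\cdots\hat p(\sigma|_{I_M})\in\{0,1\}^M.$$
This string can be computed in $\mathrm{poly}(M)$ time from $M$ values of $p$. Let $\mathcal S_r$ be the set of $r$-variate polynomials $p$ with $\Pr_\sigma[G_p(\sigma)\in E]\ge 3/4$.

**Lemma 3.2.** $|\mathcal S_r|\le 2^{2M^2}$.

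**Proof.** Let $p\in\mathcal S_r$. Let $a_j$ be the probability that the first $j$ bits of $G_p(\sigma)$, followed by $M-j$ uniform bits, form a string in $E$. We have $a_0\le1/2$ and $a_M\ge3/4$, so $a_j-a_{j-1}\ge1/(4M)$ for some $j$. By averaging, fix the bits of $\sigma$ outside $I_j$ and the last $M-j$ output bits so that this gap is preserved.

The remaining seed bits form a pair $(x,y)$. For $i\in\{0,1\}$, let $e_i(x,y)$ indicate whether the resulting string is in $E$ when its $j$th bit is set to $i$. Put $\psi=(e_0-e_1)/2$ and $\chi_p=(-1)^{\hat p}$. The gap says
$$\mathbb E_{x,y}[\psi\chi_p]\ge 1/(4M).\tag{1}$$

Each of the first $j-1$ output bits depends on at most $\log M$ specified bits of $(x,y)$, so it has a table of at most $M$ bits. The function $\psi$ is determined by $j$, these tables, and the fixed suffix. Hence there are at most $M2^{M^2+M}$ possibilities for $\psi$.

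For distinct polynomials $p$ and $p'$, the Schwartz–Zippel lemma gives
$$\mathbb E[\chi_p\chi_{p'}]=\Pr_x[p(x)=p'(x)]\le d/2^\ell\le M^{-3}.$$
Suppose $J$ polynomials satisfy (1) with the same $\psi$. Summing (1) over them and applying Cauchy–Schwarz, with $|\psi|\le1/2$, we obtain
$$\Big(\frac J{4M}\Big)^2\le\frac14\big(J+J^2M^{-3}\big).$$
Therefore $J\le8M^2$, and $|\mathcal S_r|\le8M^32^{M^2+M}\le2^{2M^2}$. $\square$

### 3.2 Recovering a Polynomial From a Hash

A *slice* of an $r$-variate polynomial is obtained as follows. Choose a power of two $r'\le r$, divide the variables into consecutive blocks of $r'$, and substitute field elements for all blocks but one. Every polynomial is a slice of itself.

Call $p$ *tame* if $G_{p'}(\sigma)\in E$ for every slice $p'$ of $p$ and every seed $\sigma$. A tame $r$-variate polynomial lies in $\mathcal S_r$, and its slices are tame.

Put $t=M^8$. For each $r$, the random string $\rho$ specifies the following independent uniform data, which we call *level $r$*:

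- a list $A_r$ of $5M^2$ points of $\mathbb F^r$;
- pairs $(x_i,h_i)\in\mathbb F^r\times\mathbb F^r$ for $i=1,\dots,t$;
- seeds $\sigma_1,\dots,\sigma_t$.

We generate each field element by reducing an $M$-bit integer modulo $q$. This uses $\mathrm{poly}(M)$ bits in total, and the resulting distribution is within statistical distance $o(1)$ of uniform. The *hash* of $p$ is its list of values $p|_{A_r}$.

We define three nondeterministic procedures by recursion on $r$. The first evaluates an alleged description $\kappa$ of a polynomial. When $r=1$, the description is a list of $d+1$ coefficients. When $r>1$, it is an array of field elements indexed by $A_{r/2}\times A_{r/2}$.

> **$\mathrm{Eval}_r(\kappa,z)$:**
>
> If $r=1$, output the value at $z$ of the polynomial with coefficients $\kappa$.
>
> Otherwise, write $z=(z_1,z_2)$ with $z_1,z_2\in\mathbb F^{r/2}$.
> For each $a\in A_{r/2}$, compute $v'(a)=\mathrm{Open}_{r/2}(\kappa(a,\cdot),z_2)$.
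> Output $\mathrm{Open}_{r/2}(v',z_1)$.

The second performs local correction.

> **$\mathrm{Correct}_r(\kappa,z)$:**
>
> For each $i\le t$, compute $\sum_{e=1}^{d+1}(-1)^{e+1}\binom{d+1}{e}\mathrm{Eval}_r(\kappa,z+eh_i)$.
>
> If all $t$ results are equal, output their common value. Otherwise *fail*.

The third takes an alleged hash $v$, which is a list of field elements indexed by $A_r$.

> **$\mathrm{Open}_r(v,z)$:** Guess a description $\kappa$. *Fail* unless all three checks succeed.
>
> 1. For each $i\le t$, check that $\Delta_d$ vanishes at $(x_i,h_i)$, using values from $\mathrm{Eval}_r(\kappa,\cdot)$.
> 2. For each $i\le t$, form the generator output on seed $\sigma_i$, using values from $\mathrm{Correct}_r(\kappa,\cdot)$. Guess and verify a certificate that this string is in $E$.
> 3. For each $a\in A_r$, check that $\mathrm{Correct}_r(\kappa,a)=v(a)$.
>
> Output $\mathrm{Correct}_r(\kappa,z)$.

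A call to $\mathrm{Open}_r$ makes $M^{O(1)}$ calls to $\mathrm{Open}_{r/2}$ and does $M^{O(1)}$ other work. Hence $\mathrm{Open}_m$ runs in time $M^{O(\log 2m)}$.

**Lemma 3.3.** *These procedures have the following properties.*

1. *For every $\rho$, every tame $r$-variate $p$, and every $z$, some path of $\mathrm{Open}_r(p|_{A_r},z)$ outputs $p(z)$.*
2. *For at least half of the strings $\rho$, the following hold for every $r$. Distinct members of $\mathcal S_r$ have distinct hashes. Whenever a path of $\mathrm{Open}_r(v,z)$ outputs a value, there is a $p\in\mathcal S_r$ with hash $v$, and the value is $p(z)$.*

**Proof.** For (1), use induction on $r$. If $r=1$, guess the coefficients of $p$. If $r>1$, guess $\kappa=p|_{A_{r/2}\times A_{r/2}}$.

The row $\kappa(a,\cdot)$ is the hash of the tame polynomial $p(a,\cdot)$. By induction, Eval can therefore obtain $v'(a)=p(a,z_2)$ for every $a$. Then $v'$ is the hash of the tame polynomial $p(\cdot,z_2)$, so Eval can output $p(z_1,z_2)$.

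Thus Eval has a correct path at every point. Along these paths Correct returns the values of $p$, and all three checks can be passed.

For (2), we also use induction. Fix the data below level $r$, and assume the conclusion holds at those levels. We bound the probability that it fails at level $r$.

First consider the hashes. Two distinct polynomials agree on $A_r$ with probability at most $(d/q)^{5M^2}\le2^{-5M^2}$. By Lemma 3.2, some pair in $\mathcal S_r$ collides with probability at most $2^{-M^2}$.

Next, for every $\kappa$ and $z$, all non-failing paths of $\mathrm{Eval}_r(\kappa,z)$ give the same value. This is immediate for $r=1$. For $r>1$, the induction hypothesis determines each $v'(a)$ and then determines the output.

Call this value $\varphi_\kappa(z)$, and put $\varphi_\kappa(z)=0$ if every path fails. The functions $\varphi_\kappa$ do not depend on the data at level $r$.

Put $\eta=M^{-3}$. For each $\kappa$, there are two cases.

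*Case A: $\Pr_{x,h}[\Delta_d\varphi_\kappa(x,h)\ne0]>\eta$.* Except with probability $(1-\eta)^t\le e^{-M^5}$, some sampled pair has $\Delta_d\varphi_\kappa(x_i,h_i)\ne0$. Then no path that guesses $\kappa$ passes check 1.

*Case B: otherwise.* By Theorem 2.3, $\varphi_\kappa$ is $2\eta$-close to a polynomial $p_\kappa$. Fix $z$. For uniform $h$, each point $z+eh$ with $1\le e\le d+1$ is uniform. So $\varphi_\kappa$ and $p_\kappa$ agree on all these points with probability at least $1-2\eta(d+1)\ge1/2$.

Except with probability $2^{-t}$, this happens for at least one sampled $h_i$. The corresponding sum in Correct then equals $p_\kappa(z)$, so $\mathrm{Correct}_r(\kappa,z)$ can output no other value.

In addition, if $p_\kappa\notin\mathcal S_r$, then except with probability $(3/4)^t$ some sampled seed has $G_{p_\kappa}(\sigma_i)\notin E$.

There are at most $q^{25M^4+M}=2^{O(M^4\log M)}$ pairs $(\kappa,z)$. By a union bound, with probability at least $1-2^{-M}$ there is no hash collision and none of the exceptional events occurs.

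In that situation, consider a non-failing path of $\mathrm{Open}_r(v,z)$. Its guess $\kappa$ must be in Case B, and all its calls to Correct return values of $p_\kappa$. Check 2 forces $p_\kappa\in\mathcal S_r$. Check 3 forces the hash of $p_\kappa$ to be $v$. The output is $p_\kappa(z)$, as required.

Summing over the $1+\log m$ levels, and adding the $o(1)$ sampling error, gives total failure probability below $1/2$. $\square$

### 3.3 The Construction

We apply these procedures to an arithmetized exhaustive search.

**Proof of Lemma 3.1.** Let $u_K$ be the lexicographically first $K$-bit string outside $E$. Its bits can be computed in $\mathrm{poly}(K)$ space. By the $\mathsf{PSPACE}$-completeness of quantified Boolean formulas [SM73], we can construct in $\mathrm{poly}(K)$ time a prenex formula $\Phi(\iota)$ whose value is the $\iota$th bit of $u_K$. Its free variables encode the index $\iota$, and its quantifier-free part is a 3CNF. Add dummy variables so that the total number $m$ of variables is a power of two.

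We use the standard arithmetization [Sha92, She92]. Let $f_0$ be the product of the degree-three polynomials representing the clauses. For a variable $y$, define
$$
\begin{aligned}
\Lambda_y f&=(1-y)f|_{y=0}+y f|_{y=1},\\
\forall_y f&=f|_{y=0}\,f|_{y=1},\\
\exists_y f&=1-(1-f|_{y=0})(1-f|_{y=1}).
\end{aligned}
$$
Eliminate the quantifiers from the inside out, applying $\Lambda_y$ for every variable $y$ before each quantifier. Recording the result after each single operation gives $m$-variate polynomials $f_0,\dots,f_L$. They have the following properties:

- The number of variables $m$, the index $L$, and a common bound $d$ on their total degrees are all $K^{O(1)}$.
- Any value of $f_0$ can be computed in $\mathrm{poly}(M)$ time.
- Any value of $f_j$ can be computed in $\mathrm{poly}(M)$ time from two values of $f_{j-1}$.
- The bits of $u_K$ are values of $f_L$ at known Boolean points.

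For the degree bound, note that each $\Lambda_y$ adds at most one to the total degree. Each quantifier is applied to a multilinear polynomial, so its result has degree at most $2m$. Taking $c$ large ensures $m,d\le M$.

Let $i$ be the least index such that $f_i$ is not tame. If all are tame, put $i=L+1$.

If $i\le L$, choose a slice $p$ of $f_i$ and a seed $\sigma$ with $G_p(\sigma)\notin E$. Set $u=G_p(\sigma)$. Let $\alpha$ specify $i$, the block and the substituted values defining the slice, and $\sigma$. This takes $O(\log L+m^2\log^2M)\le(K\log M)^c$ bits.

If $i=L+1$, set $u=u_K$ and let $\alpha$ be empty.

> **$Q(K,M,\alpha,\rho)$:**
>
> For $j=0,\dots,i-1$ in order, compute and store $v_j=f_j|_{A_m}$. For $j=0$, evaluate $f_0$ directly. For $j>0$, obtain the needed values of $f_{j-1}$ from $\mathrm{Open}_m(v_{j-1},\cdot)$.
>
> If $i\le L$, compute in the same way the $M$ values of $f_i$ that determine $G_p(\sigma)$, and output that string.
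>
> If $i=L+1$, obtain the bits of $u_K$ from $\mathrm{Open}_m(v_L,\cdot)$, and output them.

Since each $v_j$ is stored, the costs for different $j$ add. There are $\mathrm{poly}(M)$ calls to $\mathrm{Open}_m$, so the total time is $M^{O(\log K)}\le T$ for large enough $c$.

Every $f_j$ with $j<i$ is tame. By Lemma 3.3(1), for every $\rho$ some path computes all values correctly and outputs $u$.

Now suppose $\rho$ satisfies Lemma 3.3(2). If $j<i$ and $v_j$ is correct, then $f_j$ is the unique member of $\mathcal S_m$ with hash $v_j$. So $\mathrm{Open}_m(v_j,\cdot)$ can return only values of $f_j$. By induction on $j$, every non-failing path computes all hashes correctly and outputs $u$. $\square$

## 4 From Useful Properties to Explicit Constructions

We now use a useful property to remove Arthur's coins.

**Reminder of Theorem 1.3.** *For thin $E\in\mathsf{NP}$, a useful property against $E$ exists if and only if a string outside $E$ can be printed infinitely often. On both sides the algorithms are nondeterministic, run in quasi-polynomial time, and take $2^{(\log n)^\varepsilon}$ bits of advice, for every $\varepsilon>0$.*

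**Proof.** $(2)\Rightarrow(1)$. Let $V(\beta,w)$ simulate $P(|w|,\beta)$ and accept if the simulated path outputs $w$. With the correct advice, it accepts exactly one string of that length, and this string is outside $E$.

$(1)\Rightarrow(2)$. Fix $\varepsilon\in(0,1)$, and take the algorithm $V$ from (1) for the exponent $\varepsilon^3/7$. Let $N$ be a sufficiently large length at which $V$ is useful, with advice $\beta$. Let $W$ be the set of $N$-bit strings it accepts. Thus $W\ne\varnothing$ and $W\cap E=\varnothing$.

Put $\lambda=\log N$, and define $M$ and $K$ by
$$\log M=\lfloor\lambda^{\varepsilon/3}\rfloor,\qquad \log K=\lfloor(\log M)^{\varepsilon/2}\rfloor.$$
Then $M\ge K^c$ and $\log K=\Theta(\lambda^{\varepsilon^2/6})$. In particular, $N$ is quasi-polynomial in $K$.

Apply Lemma 3.1 to obtain $\alpha$, $u$, and the time bound $T=M^{c\log K}=2^{O(\lambda^{\varepsilon/2})}$. Consider the set
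$$\mathrm{Bad}=\{\rho\in\{0,1\}^T:\text{some path of }Q(K,M,\alpha,\rho)\text{ outputs a string other than }u\}.$$
It has density at most $1/2$. With $\alpha$ and $u$ hard-wired, it is recognized by a nondeterministic circuit of size at most $s=T^{c'}$, where the integer $c'$ depends only on $Q$.

For $w\in W$, let $Y_w$ be the truth table of the function that accepts $(j,a)$ exactly when $j$ is a position of $w$ and $w_j=a$. This table has length $O(N)$. Let $g$ be the constant of Theorem 2.2.

*Case 1: for some $w\in W$, the table $Y_w$ has a nondeterministic circuit $C$ of size $s^g$.* We use $C$ as advice.

> **$P_1(N,C)$:** For each position $j$, guess a bit $a_j$ and an accepting computation of $C$ on $(j,a_j)$. Output $a_1\cdots a_N$.

For each $j$, the circuit accepts $(j,w_j)$ and rejects $(j,1-w_j)$. So $P_1$ prints $w$, which is outside $E$. The advice has length $2^{O(\lambda^{\varepsilon/2})}=o(2^{(\log N)^\varepsilon})$, and the running time is $\mathrm{poly}(N)$.

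*Case 2: no $Y_w$ with $w\in W$ has such a circuit.* We use $(N,\beta,\alpha)$ as advice.

> **$P_2(N,\beta,\alpha)$:**
>
> Guess $w\in\{0,1\}^N$ and an accepting computation of $V(\beta,w)$.
>
> For each member of $H(Y_w,1^s)$, let $\rho$ be its first $T$ bits and simulate a path of $Q(K,M,\alpha,\rho)$.
>
> If all these paths output the same string, output it. Otherwise *fail*.

Since $W$ is nonempty, Lemma 3.1(2) gives a path of $P_2$ that outputs $u$.Conversely, every non-failing path has guessed some $w\in W$. By the case assumption and Theorem 2.2, at least one of the strings $\rho$ used on that path is outside Bad. The simulation on that $\rho$ can output only $u$. Hence $P_2$ prints $u$.

The running time is quasi-polynomial in $N$, and therefore in $|u|\ge K$. It remains to bound the advice. The pair $(N,\beta)$ takes
$$O\big(\lambda+2^{\lambda^{\varepsilon^3/7}}\big)=o\big(2^{(\log K)^\varepsilon}\big)$$
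bits, because $(\log K)^\varepsilon=\Theta(\lambda^{\varepsilon^3/6})$. If $|u|=K$, then $\alpha$ is empty. If $|u|=M$, then
$$|\alpha|\le(K\log M)^c=2^{O((\log M)^{\varepsilon/2})}=o\big(2^{(\log M)^\varepsilon}\big).$$

Let $P$ use one more advice bit to choose between $P_1$ and $P_2$. Each sufficiently large useful length $N$ gives a length $n\in\{N,M,K\}$ at which $P$ meets the requirements of (2). Since $K\to\infty$ as $N\to\infty$, there are infinitely many such $n$. $\square$

## 5 New Communication Lower Bounds

We first apply Theorem 1.3 to rigidity. Let $\delta$ be the constant of Theorem 2.1.

**Lemma 5.1.** *For every $k\ge1$, there is a nondeterministic quasi-polynomial-time algorithm $R_k$ with the following property. For infinitely many $n$, there is a $z\in\{0,1\}^n$ on which $R_k$ prints a $(2^{(\log n)^k},\delta)$-rigid square matrix.*

**Proof.** View the first $h^2$ bits of an $N$-bit string as an $h\times h$ matrix, where $h=\lfloor\sqrt N\rfloor$. Let $E$ consist of the strings whose matrix is not $(2^{\sqrt{\log N}},\delta)$-rigid.

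Then $E\in\mathsf{NP}$, since a low-rank approximation is a certificate. There are $2^{o(h^2)}$ matrices of rank at most $2^{\sqrt{\log N}}$. Since $\delta\le1/4$, each has at most $2^{0.82h^2}$ matrices within distance $\delta h^2$. So $E$ is thin.

Let $V$ accept a string of length $h^2$ if some accepting path of the machine of Theorem 2.1 outputs it on input $1^h$. For large $h$,
$$\frac{\log h}{C\log\log h}\ge\sqrt{2\log h}.$$
Thus $V$ satisfies Theorem 1.3(1), with no advice.

Take the algorithm $P$ of Theorem 1.3(2) for $\varepsilon=1/(5k)$. For a large length $N$ at which it succeeds with advice $\alpha$, put
$$n=2^{\lceil(\log N)^{2\varepsilon}\rceil}.$$
The pair $(N,\alpha)$ fits in an $n$-bit string $z$. Let $R_k$ decode $z$, run $P(N,\alpha)$, and output the associated matrix.

Since $\log N\le(\log n)^{5k/2}$, the running time is quasi-polynomial in $n$. Since $(\log n)^k\le\sqrt{\log N}$ for large $N$, the matrix has the claimed rigidity. $\square$

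The lower bound follows by placing the advice in Alice's input.

**Reminder of Theorem 1.2.** *For every $k$, some function in $\mathsf{NQP}$ infinitely often has a $(2^{(\log n)^k},\delta)$-rigid submatrix and Arthur–Merlin complexity $\Omega((\log n)^k)$.*

**Proof.** Let the function be zero on odd lengths. On length $2n$, write Alice's input as $(z,i)$ and Bob's as $(z',j)$, where each part has $n$ bits. Define the value to be 1 exactly when some path of $R_{k+1}(z)$ outputs a matrix whose $(i,j)$ entry exists and equals 1. This function is in $\mathsf{NQP}$, regardless of how $R_{k+1}$ behaves on incorrect advice.

Take a large $n$ and a string $z$ supplied by Lemma 5.1, and fix $z'=0^n$. The printed matrix has quasi-polynomial size, so $n$ bits suffice to index its rows and columns. All non-failing paths output this same matrix. It is therefore a submatrix of $F_{2n}$, and it is rigid for rank
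$$2^{(\log n)^{k+1}}\ge2^{(\log 2n)^k}.$$
Proposition 2.1(1) gives the communication bound. $\square$

**Reminder of Theorem 1.1.** *For time constructible $t(n)\ge2^{(\log n)^{\omega(1)}}$, some function in $\mathsf{NTIME}[t(n)]$ is outside $\mathsf{PH}^{cc}$, even with parity quantifiers.*

**Proof.** Define a universal function $U$. On inputs $(1^e0^{n-e}x,\;0^ny)$ with $|x|=|y|=n$ and $e<n$, simulate the $e$th nondeterministic machine on $(x,y)$. Accept if it accepts before the simulation has used $t(2n)$ steps. Reject all other inputs. Then $U\in\mathsf{NTIME}[t]$.

Fix $k$, and let $F$ be the function from Theorem 1.2. The simulation has polynomial overhead, and $t$ eventually exceeds every quasi-polynomial. So $F_n$ is a submatrix of $U_{2n}$ for all sufficiently large $n$.

It follows that for every $k$, the $\delta$-probabilistic rank of $U_{2n}$ exceeds $2^{(\log n)^k}$ infinitely often. By Proposition 2.1(2), $U$ has no constant-depth two-party circuits of quasi-polynomial size, even with XOR gates. $\square$

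Finally, the advice can be stored in the input length, as in [Wil13].

**Proof of Corollary 1.1.** On input $1^N$, write $N$ in binary as $1z$, and put $n=|z|$. Run $R_{k+1}(z)$. If it outputs an $h\times h$ matrix $B$, output the $N\times N$ matrix
$$B'(i,j)=B(i\bmod h,\;j\bmod h).$$
This takes $\mathrm{poly}(N)$ time.

For the infinitely many $z$ given by Lemma 5.1, the output is unique. When $n$ is large, we have $h\le N$, and $B'$ contains disjoint copies of $B$ covering at least a quarter of its entries.

Any approximation to $B'$ with at most $\delta N^2/4$ errors therefore restricts to an approximation of some copy of $B$ with at most $\delta h^2$ errors. Its rank must exceed
$$2^{(\log n)^{k+1}}\ge2^{(\log\log N)^k}.$$
So we may take $\delta'=\delta/4$. $\square$

## 6 Conclusion

For any $\mathsf{NP}$-checkable notion of simplicity that is thin, certifying some hard object is enough to construct a canonical one, at the cost of quasi-polynomial time and short advice. Three questions remain.

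- *Is there a function in $\mathsf{NP}$ with Arthur–Merlin complexity at least $k\log n$, for each constant $k$?* Our proof loses a superpolynomial factor in two places: the rank in Theorem 2.1 is $h^{o(1)}$, and the recursion in Lemma 3.3 has logarithmic depth.

- *Does some function in $\mathsf{NEXP}$ require $n^{\Omega(1)}$ Arthur–Merlin communication?* An analogue of Theorem 1.3 with polylogarithmic advice would suffice. The corresponding issue for circuits is the half-exponential barrier; see [RW26] for recent progress and [CHR25] for algebrization obstacles.

- *Is $\mathsf{EXP}\not\subset\mathsf{AM}^{cc}$?* We use nondeterminism both to guess the hard string and to supply Merlin's replies, and we do not know how to remove either use.
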